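\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HL}{H^{\rm LL}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\one}{\mathbf{1}}

\title{Three-body correction to the Lieb--Liniger energy\\ of a Bose gas in a thin waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three-dimensional bosons with a repulsive interaction, possibly with a hard core, in a harmonic waveguide of width $r$. At fixed one-dimensional coupling $g$, the limit $r\to0$ is known to be described by the Lieb--Liniger model \cite{LSY,SY}. We prove that the first correction is an attractive three-body contact interaction of strength $\frac32\log(\frac43)\,g^2r^2$, as predicted in the physics literature. The result holds for the zero temperature pressure in the thermodynamic limit, at every coupling and every positive chemical potential. It also holds for every eigenvalue at fixed particle number.
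\end{abstract}

\section{Introduction}

We study $N$ bosons that move along a ring $\T_L=\R/L\mathbb{Z}$, $L\ge1$, and are confined in the two other directions by a harmonic potential of width $r\ll1$. With $x=(z,y)\in\T_L\times\R^2$, the Hamiltonian is
\begin{equation}\label{H}
H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+r^{-4}|y_j|^2-2r^{-2}\big)+\sum_{i<j}V_r(x_i-x_j),
\end{equation}
acting on symmetric functions. We assume that $V_r:\R^3\to[0,\infty]$ is measurable and radial, and that it vanishes for $|x|\ge R_0r^2$, with $R_0$ fixed. The operator is defined through its quadratic form, so hard cores are allowed.

The strength of the interaction is measured by a two-body problem in the waveguide. Let $d\gamma=(2\pi r^2)^{-1}e^{-|y|^2/2r^2}dy$ be the distribution of the difference of two transverse coordinates in the ground state of the oscillator. Write $\bar\psi(z)=\int\psi(z,y)\,d\gamma$. We define the one-dimensional coupling $g$ by
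\begin{equation}\label{defg}
\Big(\frac1g+\frac14\Big)^{-1}=\inf\Big\{\int_{\R^3}\big(2|\nabla\psi|^2+V_r|\psi|^2\big)\,dz\,d\gamma\ :\ \bar\psi(1)=\bar\psi(-1)=1\Big\}.
\end{equation}
This says that the transverse average of the even zero energy scattering solution is proportional to $1+g|z|/4$ outside the range of $V_r$, as it is for the potential $g\delta(z)$. \emph{We assume throughout that $g\in(0,\infty)$ does not depend on $r$.} For hard spheres of radius $a\ll r$ one has $g\simeq4a/r^2$ \cite{Ol,LSY}, so the assumption fixes $a\simeq gr^2/4$.

As $r\to0$, the system is described by the Lieb--Liniger Hamiltonian \cite{LL}
\[
\HL_N=-\sum_{j=1}^N\partial_{z_j}^2+g\sum_{i<j}\delta(z_i-z_j)
\]
on $L^2_s(\T_L^N)$. For the ground state energy this was proved by Lieb, Seiringer and Yngvason \cite{LSY}, whose analysis covers large particle numbers. Seiringer and Yin \cite{SY} extended the result to excited eigenvalues and eigenfunctions. At fixed $N$, their relative error is of order $(a/r)^{1/8}\sim r^{1/8}$. For the time evolution at weak coupling, see \cite{Bo} and the references there. These works all concern the leading order.

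The physics literature predicts two corrections, both caused by virtual transverse excitations. The first is Olshanii's shift of the relation between $g$ and $a$ \cite{Ol}, which is already contained in \eqref{defg}. The second is the three-body interaction
\begin{equation}\label{pred}
-\kappa r^2\,T,\qquad T=\sum_{i<j<k}\delta(z_i-z_j)\delta(z_i-z_k),\qquad \kappa=\frac32\log\Big(\frac43\Big)g^2 .
\end{equation}
In physical units, its strength is $12\log(4/3)\hbar\omega a^2$. It was found at the mean-field level by Muryshev et al.\ \cite{MSESL}. Mazets, Schumm and Schmiedmayer \cite{MSS} proposed it as the mechanism that breaks integrability in quasi-one-dimensional gases; see also \cite{TPG,Pr,TN}. These derivations use formal perturbation theory or zero-range models. To our knowledge, \eqref{pred} has not been derived from \eqref{H}, even for $N=3$.

In this paper we prove \eqref{pred} as a statement about energies. Fix $\mu>0$ and set
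\[
\Omega_L=\min_{N\ge0}\big(\inf\operatorname{spec}H_N-\mu N\big),\qquad p_r=-\lim_{L\to\infty}\Omega_L/L .
\]
Define $\Omega^{\rm LL}_L$ and $p^{\rm LL}$ in the same way from $\HL_N$. The density of $T$ in the infinite Lieb--Liniger gas is defined with the bounded approximation
\[
O_s=\frac{3}{4\pi s^3}\int_{\T_L}\one\big(\exists\, i<j<k:\ |z_i-x|^2+|z_j-x|^2+|z_k-x|^2<s^2\big)\,dx .
\]
Let $\tau_s$ be its largest density in approximate ground states,
\begin{equation}\label{taus}
\tau_s=\lim_{\eps\downarrow0}\,\limsup_{L\to\infty}\ \sup\Big\{\frac{\la\ph,O_s\ph\ra}{L}\ :\ N\geq 0,\ \|\ph\|=1,\ \la\ph,\HL_N\ph\ra-\mu N\le\Omega_L^{\rm LL}+\eps L\Big\}.
\end{equation}
This number depends only on $s$, $g$ and $\mu$.

\begin{theorem}\label{thm:main}
Let $V_r$ be as above and let $g,\mu>0$. Then the limit $\tau=\lim_{s\to0}\tau_s$ exists, $0<\tau<\infty$, and
\[
p_r=p^{\rm LL}+\frac32\log\Big(\frac43\Big)\,g^2\,\tau\,r^2+o(r^2)\qquad\text{as }r\to0 .
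\]
\end{theorem}

In finite volume we also obtain the excited levels. Eigenfunctions of $\HL_N$ are continuous, so $T$ defines a sesquilinear form $T(\ph,\ph')$ on each eigenspace.

\begin{theorem}\label{thm:fixed}
Fix $N$ and $L$. Let $E_1\le E_2\le\dots$ be the eigenvalues of $H_N$, and let $\eps_1\le\eps_2\le\dots$ be those of $\HL_N$. Let $\eps=\eps_{j+1}=\dots=\eps_{j+d}$ have multiplicity $d$, and let $t_1\ge\dots\ge t_d$ be the eigenvalues of $T$ on its eigenspace. Then, as $r\to0$,
\[
E_{j+l}=\eps-\kappa\,t_l\,r^2+o(r^2),\qquad l=1,\dots,d .
\]
\end{theorem}

{\it Remarks.}
\begin{itemize}
\item[1)] In Theorem \ref{thm:main} the thermodynamic limit is taken first, and no smallness of $g$ is assumed. In both theorems the correction depends on $V_r$ only through $g$.

\item[2)] Theorem \ref{thm:fixed} gives no correction for $N=2$, and a strictly negative one for the ground state with $N=3$. The two-particle ground state energy of $\HL_2$ has a positive derivative in $g$. Hence no $r$-dependent choice of the coupling makes the Lieb--Liniger model accurate to $o(r^2)$ for both $N=2$ and $N=3$.

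\item[3)] Since the correction is attractive, it selects the ground state with the largest three-body contact. This is the reason for the supremum in \eqref{taus}. One expects all approximate ground states to have the same local correlations. In that case $\tau=\rho^3g_3/6$, where $\rho$ is the density and $g_3$ is the local three-body correlation computed in \cite{CSZ}. We neither prove nor use this uniqueness statement, so we do not evaluate $\tau$ in closed form.

\item[4)] The constant $\kappa$ can be understood by second order perturbation theory, as in \cite{MSESL}. Let $b$ be the transverse ground state. At linear density $\rho$, the mean field $8\pi a\rho b^2$ couples $b$ to the radial modes $b_n$. These have excitation energies $4n/r^2$, and $\la b_n,b^3\ra=2^{-n}/(2\pi r^2)$. With $g=4a/r^2$, the energy per unit length changes by
\[
-g^2\rho^3\sum_{n\ge1}\frac{4^{-n}}{4n/r^2}=-\kappa r^2\,\frac{\rho^3}{6}.
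\]
Our proof proceeds differently. As in \cite{Dy,LSY,SY}, we multiply one-dimensional wave functions by a Jastrow factor. We build it from the exact scattering solution in the waveguide, divided by the one-dimensional solution. This factor intertwines $H_N$ and $\HL_N$ up to a three-body term, which we compute. The same identity gives the upper and the lower bounds.
\end{itemize}

\section{Renormalized wave functions and proof of Theorems \ref{thm:main} and \ref{thm:fixed}}

We first divide all wave functions by $\prod_jb(y_j)$. The one-particle space becomes $L^2(dz\,d\gamma_1)$, with $d\gamma_1=(\pi r^2)^{-1}e^{-|y|^2/r^2}dy$, and
\[
H_N=\sum_jh_j+\sum_{i<j}V_r(x_i-x_j),\qquad h=-\Delta+2r^{-2}y\cdot\nabla_y .
\]
The quadratic form of $h$ is $\|\nabla\psi\|^2$. We identify $L^2_s(\T_L^N)$ with the functions that do not depend on $y_1,\dots,y_N$. Let $P_i$ be the average over $y_i$, and set $Q_i=1-P_i$ and $P=\prod_iP_i$. Then $h_i\ge2r^{-2}Q_i$. On functions of $x_1-x_2$, the operator $h_1+h_2$ acts as $-2\cL$, where $\cL=\Delta-r^{-2}y\cdot\nabla_y$ is symmetric on $L^2(dz\,d\gamma)$. All wave functions can be taken real.

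From now on $r$ is small, and
\[
a_0=R_0r^2,\qquad R=r|\log r|^2,\qquad z_{ij}=z_i-z_j .
\]
We fix an even function $\theta\in C_c^\infty((-2,2);[0,1])$ with $\theta=1$ on $[-1,1]$. We write $A\lesssim B$ for $A\le CB$, and $A\lap B$ for $A\le C|\log r|^CB$. Constants may depend on $g,R_0,\mu$ and on the constants in the hypotheses, but not on $r$, $N$ or $L$.

Let $\vartheta$ be an even function on $\T_L$ that equals $\log(1+g|z|/4)$ for $|z|\le1/4$, is smooth away from $0$, and is constant for $|z|\ge1/3$. Define
\begin{equation}\label{omega}
\omega(z,z')=\frac{g^2}{16}\big(2+\operatorname{sgn}(zz')\big)\sum_{n\ge1}4^{-n}e^{-\sqrt{2n}\,(|z|+|z'|)/r}\,\one(|z|,|z'|\le R),
\end{equation}
and let $W=\sum\omega(z_{ij},z_{ik})$, summed over all distinct $i,j,k$. The kernel $\omega$ is non-negative and bounded. Since $\sum_n4^{-n}/n=\log(4/3)$,
\begin{equation}\label{intomega}
6\int\omega\,dz\,dz'=\kappa r^2+O(r^\infty).
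\end{equation}
Thus $W$ is a regularization of $\kappa r^2T$. The next lemma, proved in Section \ref{sec:two}, provides the two-body correlation factor.

\begin{lemma}\label{lem:f}
There is a function $f=1+w$ on $\T_L\times\R^2$, bounded uniformly in $r$, depending only on $|z|$ and $|y|$, and equal to $1$ for $|z|\ge R$, with the following properties.
\begin{itemize}
\item[(i)] $\int V_rf^2\,dz\,d\gamma<\infty$ and, in the sense of quadratic forms,
\[
(-2\cL+V_r)f=g\delta(z)f+4\vartheta'\partial_zf+e .
\]
Here $e$ is supported in $|z|\le R$, and $\sup_z\|e(z,\cdot)\|_{L^2(\gamma)}=O(r^\infty)$.
\item[(ii)] $|w|\lap r+\min\{1,r^2/|x|\}$. For $|x|\ge2a_0$ we have $|\nabla f|\lap1+r^2/|x|^2$. Moreover, $\int_{|x|\le2a_0}|\nabla f|^2dx\lesssim r^2$.
\item[(iii)] $|\bar w|\lesssim r^2$ and $|\bar w'|\lesssim\one(|z|\le a_0)+O(r^\infty)$.
\item[(iv)] The function $\tilde\omega(z,z')=\int\nabla f(z,y_1-y_2)\cdot\nabla f(z',y_1-y_3)\,d\gamma_1^{\otimes3}$ satisfies $\|\tilde\omega-\omega\|_{L^1}\lap r^3$.
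\end{itemize}
\end{lemma}

Next we need bounds on correlation functions. For a symmetric $N$-particle function $\psi$, let
\[
\psi_k(x_1,\dots,x_k)=\sqrt{\tfrac{N!}{(N-k)!}}\ \psi(x_1,\dots,x_k,\cdot),\qquad \sigma_k[\psi]=\|\psi_k\| .
\]
The norm is taken in the remaining $N-k$ variables. Thus $\sigma_k^2$ is the $k$-particle density, $\sigma_0=\|\psi\|$, and $\sigma_k=0$ for $k>N$. Let $\tilde\sigma_k(z_1,\dots,z_k)$ be the $L^2(\gamma_1^{\otimes k})$-norm of $\sigma_k$. We call $\psi$ \emph{tame} if
\begin{equation}\label{tame}
\sigma_k[\psi]\le C_k\prod_{i=1}^ke^{|y_i|^2/4r^2}\qquad\text{for all }k\ge0 .
\end{equation}
This implies $\tilde\sigma_k\lesssim1$. If $\psi$ is also normalized, it implies $N\lesssim L$.

We use two families of Hamiltonians, namely $H_N$ and
\[
H^\beta_N=\HL_N-\beta O_s,\qquad0\le\beta\le s^2,
\]
where $s$ is smaller than a fixed constant. Adding a particle changes $\beta O_s$ by at most $1$. No constant in the next three statements depends on $\beta$ or $s$. For either family, let $E_0(n)$ be the ground state energy of $n$ particles. We say that a number $E$ is \emph{low} in the $N$-particle sector if
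\[
E\le E_0(N-k)+C_0k\qquad\text{for }1\le k\le N .
\]
For example, $\mu N+\min_n(E_0(n)-\mu n)$ is low, with $C_0=\mu$. Bounded eigenvalues of $H_N$ and $\HL_N$ are also low.

\begin{prop}\label{prop:apriori}
Let $H$ be $H_N$ or $H_N^\beta$, and let $E$ be low.
\begin{itemize}
\item[(i)] For all $\psi$, $k$ and $t>0$,
\[
\sigma_k[e^{-t(H-E)}\psi]\le e^{(C_0+1)kt}\,e^{-t(h_1+\dots+h_k)}\sigma_k[\psi].
\]
\item[(ii)] Normalized eigenfunctions of $H$ with eigenvalue $E$ are tame.
\item[(iii)] The minimum defining $\Omega_L$ is attained, the limit $p_r$ exists, and $|\Omega_L+Lp_r|\le C$. The same holds for the corresponding quantities $\Omega^\beta_L$ and $p^\beta$ of the family $H^\beta_N$.
\end{itemize}
\end{prop}

This is proved in Appendix \ref{app:apriori}. Appendix \ref{app:LL} contains the proof of the following one-dimensional estimates. We write $D_{ij}=\partial_{z_i}-\partial_{z_j}-2\vartheta'(z_{ij})$.

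\begin{lemma}\label{lem:reg}
\begin{itemize}
\item[(i)] Let $E$ be low for $H^\beta_N$. Let $\ph$ be in the domain of $H_N^\beta$, with $\sigma_k[\ph]\lesssim1$ and $\sigma_k[(H^\beta_N-E)\ph]\lesssim1$ for $k\le5$. Then the vector-valued function $\ph_3$ is bounded in $C^{1/2}(\T_L^3)$, and
\begin{equation}\label{Dbound}
\|D_{12}\ph_2(z_1,z_2)\|\lesssim|z_{12}|^{1/3}\qquad\text{for }|z_{12}|\le1/4 .
\end{equation}
\item[(ii)] There is $c>0$ such that, for large $L$, every normalized state $\ph$ attaining $\Omega^{\rm LL}_L$ satisfies $T(\ph,\ph)\ge cL$.
\end{itemize}
\end{lemma}

From here on we assume that
\begin{equation}\label{range}
L\le\Lambda r^{-2},\qquad N\lesssim L,
\end{equation}
with $\Lambda$ large but fixed. Constants in Propositions \ref{prop:Q}, \ref{prop:J} and Theorem \ref{thm:transfer} may depend on $\Lambda$. In such boxes, low eigenfunctions are close to the transverse ground state.

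\begin{prop}\label{prop:Q}
Let $\Psi$ be a normalized eigenfunction of $H_N$ with a low eigenvalue. Then
\begin{equation}\label{Qbound}
\|\Psi-P\Psi\|^2\le\sum_i\|Q_i\Psi\|^2\lap r^3L .
\end{equation}
If $N$ and $L$ are fixed, there is a function $v$ with $\|v\|_{H^{5/4}(\T_L^N)}\lesssim1$ and $\|P\Psi-v\|\lesssim r^2$.
\end{prop}

The proof is given in Section \ref{sec:Q}. We now define the map from one to three dimensions. With $m=200$, set
\[
\cM=r^{3/2}\sum_{i<j}\theta(z_{ij}/R)+\sum_{i_1,\dots,i_m\text{ distinct}}\ \prod_{l=2}^m\theta\big(z_{i_1i_l}/\sqrt r\big),\qquad \chi=\theta(2\cM),
\]
and, for $\ph\in L^2_s(\T_L^N)$,
\[
J\ph=\chi F\ph,\qquad F=\prod_{i<j}f(x_i-x_j).
\]
The cutoff $\chi$ removes configurations with large clusters or with too many close pairs.

\begin{prop}\label{prop:J}
If $\Psi$ is tame, then $\|J^*\Psi-P\Psi\|\lap r^{1/4}$ and $\sigma_k[J^*\Psi]\le(1+o(1))\tilde\sigma_k[\Psi]$. If $\ph\in L^2_s(\T_L^N)$ is tame, then $\|J\ph-\ph\|\lap r^{1/4}$, and $J\ph$ is tame and satisfies \eqref{Qbound}.
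\end{prop}

The central step is the following intertwining identity. It is proved, together with Proposition \ref{prop:J}, in Section \ref{sec:three}.

\begin{theorem}\label{thm:transfer}
Let $\ph$ be a bounded function in the domain of $\HL_N$. Assume \eqref{Dbound}, $\|\nabla\ph\|^2\lesssim L$, and $\sigma_k[\ph]\lesssim1$ for $k\le6$. Then $J\ph$ is in the domain of $H_N$, and $\|W\ph\|^2\lap r^2L$. For every tame $\Psi$ satisfying \eqref{Qbound},
\begin{equation}\label{transfer}
\big|\la H_NJ\ph,\Psi\ra-\la J\HL_N\ph,\Psi\ra+\la\ph,W\Psi\ra\big|\lap r^{2+1/20}L .
\end{equation}
\end{theorem}

These statements imply the main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $L=\Lambda r^{-2}$, so that the error in \eqref{transfer} is $o(1)$. In this proof, $o(1)$ refers to $r\to0$ with all other parameters fixed. Constants $C$ do not depend on $\Lambda$, on $s$, or on the parameter $\lambda$ introduced below.

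Let $B_s(x)$ be the ball of radius $s$ around $(x,x,x)$. Let $X$ be the number of triples $i<j<k$ with $(z_i,z_j,z_k)\in B_s(x)$. Then $0\le X-\one(X\ge1)\le X(X-1)$. In a tame state the right side has expectation $O(s^4)$, because it involves at least four particles. Hence, for tame $\psi$,
\begin{equation}\label{count}
\la\psi,O_s\psi\ra=\frac16\int_{\T_L}dx\,\frac1{|B_s|}\int_{B_s(x)}\tilde\sigma_3[\psi]^2+O(sL).
\end{equation}

{\it Upper bound on the energy.} Let $\beta=\kappa r^2$, and let $\ph$ be a normalized $N$-particle state attaining $\Omega^\beta_L$. It is tame by Proposition \ref{prop:apriori}. Lemma \ref{lem:reg} applies to it, and $\|\nabla\ph\|^2\lesssim L$. By the H\"older continuity of $\ph_3$, \eqref{intomega} and \eqref{count},
\begin{equation}\label{OT}
\la\ph,W\ph\ra=\beta\,T(\ph,\ph)+o(1),\qquad|T(\ph,\ph)-\la\ph,O_s\ph\ra|\le C\sqrt s\,L .
\end{equation}
We have $(\HL_N-\mu N-\Omega^\beta_L)\ph=\beta O_s\ph$, and this vector has norm at most $C\Lambda s^{-3}$. Theorem \ref{thm:transfer} with $\Psi=J\ph$ and Proposition \ref{prop:J} give
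\[
\la J\ph,(H_N-\mu N-\Omega_L^\beta)J\ph\ra=\beta\la\ph,O_s\ph\ra-\la\ph,W\ph\ra+o(1)\le C\Lambda\sqrt s+o(1).
\]
Since $\|J\ph\|\to1$, it follows that $\Omega_L\le\Omega_L^\beta+C\Lambda\sqrt s+o(1)$. Using the states in \eqref{taus} as trial states for $H^\beta_N$ shows that $p^\beta\ge p^{\rm LL}+\beta\tau_s$. We apply Proposition \ref{prop:apriori}(iii), divide by $\Lambda=r^2L$, and let $r\to0$ and then $\Lambda\to\infty$. The result is
\begin{equation}\label{one}
\liminf_{r\to0}\ r^{-2}(p_r-p^{\rm LL})\ge\kappa\tau_s-C\sqrt s .
\end{equation}

{\it Lower bound on the energy.} Let $\Psi$ be a normalized $N$-particle state attaining $\Omega_L$. We need an upper bound on $\delta_r=\Omega_L^{\rm LL}-\Omega_L$, so we may assume $\delta_r>0$. For large $\lambda$, put
\[
K=\HL_N-\mu N-\Omega_L^{\rm LL}\ge0,\qquad u=J^*\Psi,\qquad\ph=\lambda(K+\lambda)^{-1}u .
\]
Propositions \ref{prop:Q} and \ref{prop:J} give $\|\Psi-u\|\to0$. Taking the Laplace transform in Proposition \ref{prop:apriori}(i), we obtain
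\begin{equation}\label{resolv}
\sigma_k[\ph]\le(1+o(1))\,\lambda(-\Delta+\lambda-C)^{-1}\tilde\sigma_k[\Psi]\le C\qquad(k\le6).
\end{equation}
Since $K\ph=\lambda(u-\ph)$, Lemma \ref{lem:reg}(i) applies to $\ph$, with constants depending on $\lambda$. Moreover $\|\nabla\ph\|^2\le\lambda\|u\|^2+\mu N\|\ph\|^2$. Finally, $\ph$ is bounded, because $u$ is bounded by \eqref{tame} with $k=N$.

We can therefore insert $H_N\Psi=(\mu N+\Omega_L)\Psi$ in \eqref{transfer}. This gives $\la(K+\delta_r)\ph,u\ra=\la\ph,W\Psi\ra+o(1)$. Using $u=\ph+K\ph/\lambda$, we rewrite it as
\begin{equation}\label{key}
\la\ph,K\ph\ra+\lambda\|u-\ph\|^2+\delta_r\la\ph,u\ra=\la\ph,W\Psi\ra+o(1).
\end{equation}
The three terms on the left are non-negative. The right side is at most $C\Lambda+o(1)$, by \eqref{resolv} and \eqref{intomega}. Hence
\[
\la\ph,K\ph\ra\le C\Lambda+o(1),\qquad\|\Psi-\ph\|^2\le C\Lambda/\lambda+o(1).
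\]
For $\lambda\gg\Lambda$, the state $\ph/\|\ph\|$ thus has an excess energy $o(L)$. By \eqref{taus} and $\|O_s\|\le Ls^{-3}$,
\begin{equation}\label{OPsi}
\la\Psi,O_s\Psi\ra\le L\big(\tau_s+Cs^{-3}\sqrt{\Lambda/\lambda}+o(1)\big).
\end{equation}

We now compare $W$ with $O_s$. Let $\sigma=\tilde\sigma_3[\Psi]$. Proposition \ref{prop:apriori}(i) implies $\sigma\le e^{Ct}e^{t\Delta}\sigma$ for all $t>0$. Since $\sigma$ is bounded, $-\Delta\sigma\le C$ in the sense of distributions. Therefore
\[
\sigma\le\sigma^s+Cs^2,
\]
where $\sigma^s$ is the average of $\sigma$ over balls of radius $s$. The function $\sigma^s$ has Lipschitz constant at most $C/s$. So \eqref{resolv} gives $\sigma_3[\ph]\le\sigma^s+Cs^2+C/(s\sqrt\lambda)+o(1)$. As $\omega\ge0$, we conclude that
\begin{align*}
\la\ph,W\Psi\ra&\le\int\omega(z_{12},z_{13})\,\sigma_3[\ph]\,\sigma\,dz_1dz_2dz_3\\
&\le\frac{\kappa r^2}6\int_{\T_L}\sigma^s(x,x,x)^2dx+C\Lambda\Big(s^2+\frac1{s\sqrt\lambda}\Big)+o(1).
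\end{align*}
By Jensen's inequality and \eqref{count}, the first term is at most $\kappa r^2\la\Psi,O_s\Psi\ra+C\Lambda s$. We insert this and \eqref{OPsi} in \eqref{key}. Letting $r\to0$ and then $\lambda\to\infty$, we find $\limsup\delta_r\le\Lambda(\kappa\tau_s+Cs)$. Proposition \ref{prop:apriori}(iii) and the limit $\Lambda\to\infty$ give
\begin{equation}\label{two}
\limsup_{r\to0}\ r^{-2}(p_r-p^{\rm LL})\le\kappa\tau_s+Cs .
\end{equation}

The left sides of \eqref{one} and \eqref{two} do not depend on $s$. Hence they coincide, they are finite, and $\kappa\tau_s$ converges to their common value. The second estimate in \eqref{OT} also holds for states attaining $\Omega_L^{\rm LL}$. With Lemma \ref{lem:reg}(ii), it gives $\tau_s\ge c-C\sqrt s$, and so $\tau>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
By Proposition \ref{prop:apriori} and Lemma \ref{lem:reg}, Theorem \ref{thm:transfer} applies to finite linear combinations $\ph$ of eigenfunctions of $\HL_N$. Taking $\Psi=J\ph$ and using the min-max principle, we find $\limsup E_l\le\eps_l$ for every $l$. In particular, $E_l$ is low.

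Let $\Psi_l$ be orthonormal eigenfunctions of $H_N$, and let $v_l$ be the functions given by Proposition \ref{prop:Q}. Every sequence $r\to0$ has a subsequence along which $E_l\to e_l$ and $v_l\to u_l$ in $H^{9/8}$, for all $l$. By \eqref{Qbound}, the $u_l$ are orthonormal.

Let $\ph$ be an eigenfunction of $\HL_N$ with eigenvalue $\eps'$. We have $\la\ph,W\Psi_l\ra=\la W\ph,P\Psi_l\ra$, and replacing $P\Psi_l$ by $v_l$ costs $\lap r^3$. Functions in $H^{9/8}$ are continuous in the two variables $z_{12},z_{13}$, with values in $L^2$ of the remaining ones. Thus \eqref{transfer} and \eqref{intomega} give
\begin{equation}\label{fixed}
(E_l-\eps')\big(\la\ph,u_l\ra+o(1)\big)=-\kappa r^2\,T(\ph,u_l)+o(r^2).
\end{equation}
In particular $(e_l-\eps')\la\ph,u_l\ra=0$ for every such $\ph$. So $u_l$ is an eigenfunction of $\HL_N$ with eigenvalue $e_l$. Orthonormality implies $e_l\ge\eps_l$, hence $e_l=\eps_l$.

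It follows that $u_{j+1},\dots,u_{j+d}$ form a basis of the eigenspace of $\eps$. For these indices, \eqref{fixed} with $\ph=u_l$ shows that $(\eps-E_l)/(\kappa r^2)$ converges. With general $\ph$ in the eigenspace, it shows that $u_l$ is an eigenvector of $T$ and that the limit is its eigenvalue. The limits are therefore $t_1,\dots,t_d$, in this order, for every subsequence.
\end{proof}

\section{Two-body renormalization: proof of Lemma \ref{lem:f}}\label{sec:two}

Let $f_1(z)=1+g|z|/4$, and let $\psi$ be the unique minimizer in \eqref{defg}. It is even in $z$ and radial in $y$. It is non-negative, since otherwise $|\psi|$, rescaled to satisfy the constraint, would be another minimizer. With $c_g=(1/g+1/4)^{-1}$, the Euler--Lagrange equation reads
\[
(-2\cL+V_r)\psi=\tfrac12c_g\big(\delta(z-1)+\delta(z+1)\big).
\]
Consequently, $f_0=(1+g/4)\psi+\frac g4(|z|-1)_+$ solves $(-2\cL+V_r)f_0=0$, and $\bar f_0=f_1$ for $|z|\ge a_0$.

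Comparing $\psi$ with $(\psi-\eps\xi)_+$, for test functions $\xi\ge0$ supported in $|z|<1$, shows that $\cL f_0\ge0$. This argument does not require $V_r$ to be finite. Hence $\mathfrak m=2\cL f_0\,dz\,d\gamma$ is a positive measure supported in $|x|\le a_0$. Its mass is $g$, as one sees from the slope of $\bar f_0$. Inverting $\cL$, we obtain
\begin{equation}\label{rep}
\bar f_0(z)=1+\frac14\int|z-z'|\,d\mathfrak m(x'),\qquad f_0(x)-\bar f_0(z)=-r\int G(x/r,x'/r)\,d\mathfrak m(x').
\end{equation}
Here
\[
G(x,x')=\frac12\int_0^\infty\frac{e^{-(z-z')^2/4t}}{\sqrt{4\pi t}}\big(M_t(y,y')-1\big)\,dt,
\]
and $M_t$ is the Mehler kernel,
\[
M_t(y,y')=\frac1{1-q^2}\exp\Big(\frac{|y'|^2}2-\frac{|qy-y'|^2}{2(1-q^2)}\Big),\qquad q=e^{-t}.
\]
Let $|y'|\le1$. For $t\le1$, the kernel $M_t$ and its gradient obey the two-dimensional Gaussian heat kernel bounds. For $t\ge1$ we have $|M_t-1|+|\nabla_yM_t|\lesssim e^{-t}(1+|y|)$. Therefore
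\begin{equation}\label{Gbound}
|\nabla_x^jG(x,x')|\lesssim\big(|x-x'|^{-1-j}+1+|y|\big)e^{-c|z-z'|},\qquad j=0,1 .
\end{equation}
In particular $f_0\lesssim1$ on the sphere $|x|=2a_0$. By the maximum principle, the same holds inside it. Since the energy in \eqref{defg} is bounded, $\int_{|x|\le2a_0}|\nabla f_0|^2dx\lesssim r^2$.

Choose a smooth even function $\hat f_1$ that equals $f_1$ for $|z|\ge r$, with $|\hat f_1'|\lesssim1$ and $|\hat f_1''|\lesssim1/r$. With $\theta_R=\theta(4|x|/R)$, set
\[
f=\big(\theta_Rf_0+(1-\theta_R)\hat f_1\big)/f_1 .
\]
Then $f=1$ for $|z|\ge R$. The bounds in (ii) follow from \eqref{rep} and \eqref{Gbound}.

Define $e$ by
\[
f_1e=(-2\cL+V_r)(f_1f)=-2[\cL,\theta_R](f_0-\hat f_1)-2(1-\theta_R)\hat f_1'' .
\]
Since $2f_1''=g\delta$ and $f_1'/f_1=\vartheta'$ for $|z|\le R$, this is the equation in (i). The functions $e$ and $f-f_0/f_1$ vanish for $|x|\le R/4$. In the rest of the slab $|z|\le R$ there are two cases. If $|y|\ge R/8$, the Gaussian weight is $O(r^\infty)$. If $|z|\ge R/8$, then $\hat f_1=\bar f_0$ and the exponential in \eqref{Gbound} is $O(r^\infty)$. Hence $e$, $f-f_0/f_1$ and $\nabla(f-f_0/f_1)$ are $O(r^\infty)$ in $L^2(\gamma)$, uniformly for $|z|\le R$. This proves (i). Together with the first identity in \eqref{rep}, it also proves (iii).

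For (iv), let $\Phi(z,y_1)=\int f(z,y_1-y_2)\,d\gamma_1(y_2)$. Then
\[
\tilde\omega(z,z')=\la\nabla\Phi(z,\cdot),\nabla\Phi(z',\cdot)\ra_{L^2(\gamma_1)} .
\]
Let $L_n$ be the Laguerre polynomials, and put $k_n=\sqrt{2n}/r$. The normalized radial eigenfunctions of the transverse part of $-\cL$ are $e_n=L_n(|y|^2/2r^2)$, with eigenvalues $k_n^2$. Thus
\[
f_0-\bar f_0=-\sum_{n\ge1}\frac{e_n(y)}{4k_n}\int e_n(y')\,e^{-k_n|z-z'|}\,d\mathfrak m(x').
\]
Averaging over $y_2$ maps $e_n$ to $2^{-n}\tilde e_n$, where $\tilde e_n=L_n(|y_1|^2/r^2)$. These functions are orthonormal in $L^2(\gamma_1)$, and $\la\nabla\tilde e_n,\nabla\tilde e_{n'}\ra=2k_n^2\delta_{nn'}$. We compare $\Phi$ with
\[
\Phi_0=-g\sum_{n\ge1}\frac{2^{-n}}{4k_n}\,\tilde e_n(y_1)\,e^{-k_n|z|}.
\]
For this function, $\la\nabla\Phi_0(z),\nabla\Phi_0(z')\ra=\omega(z,z')$ when $|z|,|z'|\le R$. Also $\int\|\nabla\Phi_0(z)\|\,dz\lesssim r$. We claim that
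\[
\int_{|z|\le R}\|\nabla(\Phi-\Phi_0)(z)\|\,dz\lap r^2 .
\]
There are three sources of error.
\begin{itemize}
\item The average $\bar f$ contributes $O(r^2)$, by (iii).
\item On the support of $\mathfrak m$ we have $|z'|\lesssim r^2$ and $|e_n(y')-1|\lesssim nr^2$. The gradient of $k_n^{-1}\tilde e_ne^{-k_n|z|}$ has bounded total variation in $z$. So replacing $\mathfrak m$ by a point mass $g$ at the origin costs $O(r^2)$.
\item The division by $f_1=1+O(R)$ costs $O(rR)$.
\end{itemize}
This proves the claim, and (iv) follows. \qed

\section{The three-body term: proof of Theorem \ref{thm:transfer}}\label{sec:three}

We write $f_{ij}=f(x_i-x_j)$, and similarly for other functions of two particles. We will use the following consequences of Lemma \ref{lem:f}(ii):
\begin{equation}\label{fint}
\sup_z\int w^2d\gamma\lap r^2,\qquad\int w^2\,dz\,d\gamma\lap r^3,\qquad\int|\nabla f|^2|z|^{2/3}dz\,d\gamma\lap r^{4/3}.
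\end{equation}
We also note that the measure $e^{|y|^2/2r^2}d\gamma_1$ has bounded mass and a density $\lesssim r^{-2}$. So the weights in \eqref{tame} do not affect estimates of this kind.

\subsection{Control of the Jastrow factor}

Let $\cG=\{\cM<1\}$, which contains the support of $\chi$. On $\cG$, every interval of length $\sqrt r$ contains fewer than $m$ particles. Call a pair \emph{close} if $|z_{ij}|\le R$, and call the connected components of this relation \emph{clusters}. On $\cG$ there are fewer than $r^{-3/2}$ close pairs, and each cluster has fewer than $m$ particles. By \eqref{range},
\begin{equation}\label{dchi}
|\nabla\chi|^2+|\Delta\chi|\lesssim N/r\lesssim r^{-3}.
\end{equation}

Let $\Psi$ be tame. The second sum in $\cM$ has expectation $\lesssim Lr^{(m-1)/2}$. The $n$-th moment of $\sum_{i<j}\theta(z_{ij}/R)$ is $\lesssim(1+LR)^n\lap r^{-n}$. Indeed, after expanding the power, each connected group of indices contributes at most $CLR$. Markov's inequality gives
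\begin{equation}\label{bad}
\|\one(\cM\ge1/2)\Psi\|\lesssim r^{40}.
\end{equation}

Let $F'$ be the product of any subset of the factors of $F$, and fix $(z_1,\dots,z_N)\in\cG$. Then $F'$ factorizes over the clusters, and the factors are independent under $\gamma_1^{\otimes N}$. Each factor, and also its square, has the form
\[
1+c\sum w_{ij}+O\Big(\sum w_{ij}^2\Big),\qquad c\in\{1,2\},
\]
with a bounded number of terms. By Lemma \ref{lem:f}(iii) and \eqref{fint}, its mean differs from $1$ by $\lap r^2$. There are fewer than $r^{-3/2}$ non-trivial clusters, so
\begin{equation}\label{Fone}
\int(F'-1)^2\,d\gamma_1^{\otimes N}\lap r^{1/2}\qquad\text{on }\cG .
\end{equation}
On $\cG$, a given particle appears in fewer than $m$ non-trivial factors, and these are bounded. Therefore
\begin{equation}\label{Fcond}
\int F'^{\,2}\prod_{l>k}d\gamma_1(y_l)\le C_k\qquad\text{on }\cG,\text{ uniformly in }y_1,\dots,y_k .
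\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:J}]
The statements about $J^*\Psi$ and $J\ph-\ph$ follow from \eqref{bad}, \eqref{Fone} and the Cauchy--Schwarz inequality in the transverse variables. Tameness of $J\ph$ follows from \eqref{Fcond}.

Write $F=F'F''$, where $F''$ collects the factors that involve particle $i$. Then $Q_iJ\ph=\chi F'\ph\,Q_i(F''-1)$. On $\cG$ we have $|F''-1|^2\lesssim\sum_jw_{ij}^2$. By \eqref{Fcond} and \eqref{fint},
\[
\sum_i\|Q_iJ\ph\|^2\lesssim L\int w^2dz\,d\gamma\lap r^3L. \qedhere
\]
\end{proof}

\subsection{The intertwining identity}

Let $F^{ij}$ be $F$ with the factor $f_{ij}$ omitted. Let $F^{ijk}$ be $F$ with $f_{ij}$ and $f_{ik}$ omitted. The product rule and Lemma \ref{lem:f}(i) give
\begin{equation}\label{alg}
\begin{split}
H_N(F\ph)={}&F\HL_N\ph+\sum_{i<j}F^{ij}e_{ij}\ph-2\sum_{i<j}F^{ij}(\partial_zf)_{ij}D_{ij}\ph\\
&-\sum_{i,j,k\text{ distinct}}F^{ijk}(\nabla f)_{ij}\cdot(\nabla f)_{ik}\,\ph .
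\end{split}
\end{equation}
The terms $g\delta(z_{ij})F\ph$ from the equation for $f$ have completed $-F\Delta\ph$ to $F\HL_N\ph$.

To justify \eqref{alg} for singular $V_r$, let $\xi$ be a bounded function in the form domain of $H_N$. Such functions form a core. We test the equation for $f_{ij}$ against $F^{ij}\ph\xi$, and the equation for $\ph$ against $F\xi$. The sum of these identities is the weak form of \eqref{alg}. Its right side is in $L^2$, by \eqref{Dbound} and the bounds on $\sigma_k[\ph]$. Hence $F\ph$ and $\chi F\ph$ belong to the domain of $H_N$.

We now pair $H_NJ\ph$ with $\Psi$. The commutator with $\chi$ contributes
\[
-\la2\nabla\chi\cdot\nabla(F\ph)+(\Delta\chi)F\ph,\Psi\ra .
\]
By \eqref{Fcond}, $\|\one_{\cG}\nabla(F\ph)\|^2\lap L$. So this term is $O(r^{30})$, by \eqref{dchi} and \eqref{bad}. The terms containing $e_{ij}$ are $O(r^\infty)$. It remains to treat the last two sums in \eqref{alg}.

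\subsection{Control of the two-body term}

Write $F^{ij}=F'_{ij}F''_{ij}$, where $F''_{ij}$ collects the factors that involve $i$ or $j$. Set
\[
A_{ij}=\chi F'_{ij}(\partial_zf)_{ij}D_{ij}\ph .
\]
By \eqref{Fone}, \eqref{Dbound} and \eqref{fint},
\[
\sum_{i<j}\|A_{ij}\|^2\lap r^{4/3}L .
\]
We decompose
\[
\la F''_{ij}A_{ij},\Psi\ra=\la A_{ij},(F''_{ij}-1)\Psi\ra+\la A_{ij},(1-P_iP_j)\Psi\ra+\la P_iP_jA_{ij},\Psi\ra .
\]
Let $\one_{ij}$ be the indicator of $\cG\cap\{|z_{ij}|\le R\}$, which contains the support of $A_{ij}$. On this set, $|F''_{ij}-1|^2\lesssim\sum_{k\neq i,j}(w_{ik}^2+w_{jk}^2)$. Tameness of $\Psi$ therefore gives
\[
\sum_{i<j}\|\one_{ij}(F_{ij}''-1)\Psi\|^2\lap r^4L .
\]
Since $\sum_j\one_{ij}\le m$, the assumption \eqref{Qbound} gives
\[
\sum_{i<j}\|\one_{ij}(1-P_iP_j)\Psi\|^2\le m\sum_i\|Q_i\Psi\|^2\lap r^3L .
\]
By Cauchy--Schwarz, the first two terms contribute $\lap r^{2/3+3/2}L=r^{2+1/6}L$ after summation. In the third term, $P_iP_j$ replaces $\partial_zf$ by $\bar w'$. By Lemma \ref{lem:f}(iii), its contribution is
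\[
\lesssim L\int|\bar w'(z)|\,|z|^{1/3}dz\lesssim r^{8/3}L .
\]

\subsection{Control of the three-body term}

We compare
\[
I=\sum\la\chi F^{ijk}(\nabla f)_{ij}\cdot(\nabla f)_{ik}\,\ph,\Psi\ra\qquad\text{and}\qquad I_0=\sum\la\chi(\nabla f)_{ij}\cdot(\nabla f)_{ik}\,\ph,P\Psi\ra .
\]
Note that $P\Psi$ is tame. Split $\nabla f=\mathbf n+\mathbf f$, where $\mathbf n=\nabla f\,\one(|x|\le r^{21/20})$. By Lemma \ref{lem:f}(ii),
\[
\int|\mathbf n|\,dx\lap r^{2+21/20},\qquad\int_{|x|\le r}|\nabla f|\,dx\lap r^3,\qquad|\mathbf f|\lap r^{-1/10}\one(|z|\le R).
\]
Moreover, $|\nabla f|\lap\one(|z|\le R)$ for $|x|\ge r$.

Consider first the terms of $I$ or $I_0$ that contain a factor $\mathbf n$. We integrate over all particles other than $i,j,k$, using \eqref{Fcond}, Cauchy--Schwarz and the bounds on $\sigma_3$. The integral over the argument of $\mathbf n$ is then $\lap r^{21/20}$. The integral over the argument of the other gradient is $\lap r$. These terms are therefore $\lap r^{2+1/20}L$.

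For the remaining terms, let $Y=\sum\one(|z_{ij}|,|z_{ik}|\le R)$, summed over distinct $i,j,k$. The bounds on $\sigma_k[\ph]$ for $k\le6$, together with \eqref{range}, give
\[
\|Y\ph\|^2\lesssim LR^2+(LR^2)^2\lap r^2L .
\]
Since $W\lesssim Y$, this also proves the stated bound on $\|W\ph\|$. By \eqref{Fone} and \eqref{Qbound}, the terms with two factors $\mathbf f$ in $I$ and in $I_0$ differ by
\[
\lap r^{-1/5}\Big(r^{1/4}LR^2+\|Y\ph\|\,\|\Psi-P\Psi\|\Big)\lap r^{2+1/20}L .
\]
Thus $|I-I_0|\lap r^{2+1/20}L$.

In $I_0$ we can integrate out the transverse variables, which produces the kernel $\tilde\omega$. By Lemma \ref{lem:f}(iv), replacing it by $\omega$ costs $\lap r^3L$. Finally, we remove $\chi$ using \eqref{bad}. This gives $|I-\la\ph,W\Psi\ra|\lap r^{2+1/20}L$ and completes the proof of Theorem \ref{thm:transfer}. \qed

\section{Transverse excitations: proof of Proposition \ref{prop:Q}}\label{sec:Q}

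The eigenfunction $\Psi$ is tame. Its eigenvalue satisfies $\|\nabla\Psi\|^2\le E\le C_0N\lesssim L$. We remove the interaction of particle $i$ by multiplying with
\[
\xi_i=\prod_{j\ne i}\big(1-\theta(|x_i-x_j|/a_0)\big).
\]
By \eqref{tame},
\begin{equation}\label{xi}
\sum_i\|(1-\xi_i)\Psi\|^2\lesssim L\,a_0^3\,r^{-2}\lesssim r^4L .
\end{equation}
Let $H^{(i)}$ be the Hamiltonian of the other $N-1$ particles. The function $\xi_i$ vanishes wherever $V_r(x_i-x_j)\neq0$ for some $j$. Hence, in the form sense,
\begin{equation}\label{S}
(h_i+H^{(i)}-E)\,\xi_i\Psi=S_i:=\sum_l\big((h_l\xi_i)\Psi-2\nabla_l\xi_i\cdot\nabla_l\Psi\big).
\end{equation}
The operators $h_i$ and $H^{(i)}$ commute, and $H^{(i)}-E\ge-C_0$. Therefore
\[
\|Q_i\xi_i\Psi\|\le2\|h_i^{-1}Q_iS_i\| .
\]

The part of $S_i$ outside $\cG$ is negligible. Indeed, the eigenvalue equation gives
\[
\|\nabla((1-\chi)\Psi)\|^2\le E\|(1-\chi)\Psi\|^2+\||\nabla\chi|\Psi\|^2 .
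\]
So $\|\one_{\cG^c}\nabla\Psi\|\lesssim r^{38}$, by \eqref{dchi} and \eqref{bad}. Since $|S_i|\lesssim N^2r^{-4}|\Psi|+Nr^{-2}|\nabla\Psi|$, we get $\|\one_{\cG^c}S_i\|\lesssim r^{30}$.

On $\cG$, each particle has fewer than $m$ neighbours within distance $2a_0$. Thus
\begin{equation}\label{Snorm}
\sum_i\|\one_{\cG}S_i\|^2\lesssim r^{-4}\|\nabla\Psi\|^2+r^{-8}\sum_{i<j}\|\one(|x_i-x_j|\le2a_0)\Psi\|^2\lesssim r^{-4}L .
\end{equation}
Fix the positions of the other particles. As a function of $x_i$, $\one_{\cG}S_i$ is supported in a set $A$ that meets each slab of width $r$ in a volume $\lesssim r^6$. Let $\psi=Q_i\psi$ be a one-particle function. We apply the Sobolev embedding $H^2\subset L^\infty$, on the scale $r$, to $b\psi$ in each slab. With norms on the right taken with respect to Lebesgue measure, this gives
\[
\int_A|b\psi|^2dx\lesssim r^6\big(r^{-3}\|b\psi\|_{2}^2+r\|\nabla^2(b\psi)\|_{2}^2\big).
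\]
The domain estimate for the harmonic oscillator and the bound $h_i\ge2r^{-2}Q_i$ show that the right side is $\lesssim r^7\|h_i\psi\|^2$. By duality, $\|h_i^{-1}Q_i\one_A\|^2\lesssim r^7$. With \eqref{Snorm}, we obtain $\sum_i\|Q_i\xi_i\Psi\|^2\lesssim r^3L$. Together with \eqref{xi}, this proves \eqref{Qbound}.

Now let $N$ and $L$ be fixed. For $\psi=P_i\psi$,
\[
\|\one_A\psi\|^2\lesssim r^4\|\psi\|_\infty^2\lesssim r^4\|\psi\|^2_{H^{3/4}(\T_L)} .
\]
By duality and \eqref{Snorm}, $\|(1-\partial_{z_i}^2)^{-3/8}P_iS_i\|\lesssim1$. Then \eqref{S} implies
\[
\|(1-\partial_{z_i}^2)^{5/8}P\xi_i\Psi\|\lesssim1 .
\]
Let $\Pi_i$ project onto the momenta $(p_1,\dots,p_N)$ for which $i$ is the first index maximizing $|p_i|$. The function $v=\sum_i\Pi_iP\xi_i\Psi$ is bounded in $H^{5/4}$. By \eqref{xi}, $\|P\Psi-v\|\lesssim r^2$. \qed

\appendix

\section{A-priori bounds: proof of Proposition \ref{prop:apriori}}\label{app:apriori}

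Part (i) is a semigroup version of the differential inequalities for densities introduced in \cite{HO}. Let $H'$ be the Hamiltonian of the last $N-k$ particles. The pair interactions are non-negative, and each particle changes $\beta O_s$ by at most $1$. The Feynman--Kac formula therefore gives
\[
|e^{-tH}\psi|\le e^{kt}\,\big(e^{-t(h_1+\dots+h_k)}\otimes e^{-tH'}\big)|\psi| .
\]
We take the norm in the last $N-k$ variables and use $H'-E\ge-C_0k$. This proves (i).

For (ii) and (iii) we need a superstability bound. Let $n_I$ be the number of particles in $I$.

\begin{lemma}\label{lem:super}
For every $A>0$ there is $C_A$ with the following property. If $r$ is small enough, depending on $A$, then
\[
H_N\ge An_I-C_A|I|
\]
for all $N$ and all intervals $I\subset\T_L$ with $|I|\ge1$. The same bound holds for $\HL_N$.
\end{lemma}

\begin{proof}
We first show that two particles in a cell of length $\ell\le1$, with Neumann boundary conditions, have energy at least $c/\ell$ when $r\ll\ell$. Fix the center of mass, with its longitudinal coordinate in the middle half of the cell. The relative wave function $\psi$ is then defined for $|z|\le\ell/2$, and $\bar\psi$ is even. Let $q(\psi)$ be the energy in \eqref{defg}, restricted to this slab.

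Cut off $\psi-\bar\psi$ in the region $\ell/4\le|z|\le\ell/2$, and extend $\bar\psi$ by a constant. Since $\|\psi-\bar\psi\|\le r\|\nabla\psi\|$, the energy increases at most by a constant factor. So \eqref{defg} gives $|\bar\psi(\ell/2)|^2\lesssim q(\psi)$, and hence $\|\psi\|^2\lesssim\ell\,q(\psi)$. The Poincar\'e inequality on the two-particle cell extends this bound from the region considered to the whole cell. The same argument applies to $\HL_2$.

As in \cite{LY}, we now group the particles in pairs and drop the other interactions. This shows that $n$ particles in the cell have energy at least $c(n-1)/(2\ell)$. Divide $I$ into equal cells whose length $\ell$ is a small multiple of $1/A$. Summing over the cells proves the lemma.
\end{proof}

{\it Proof of (ii).} Let $\Psi$ be the eigenfunction. Divide $\T_L$ into equal cells with lengths in $[1/2,1]$, and let $n_j$ be the number of particles in cell $j$. Fix a large $k$, and let $M=\max_j\la\Psi,n_j^k\Psi\ra$. Say that the maximum is attained in cell $0$. If $k>N$ then $M\le k^k$, so we assume $k\le N$.

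Let $d(z)$ be the distance from cell $0$, and set $\zeta=\exp(-\sum_{i\le k}d(z_i))$. We have
\[
\la\zeta\Psi,(H-E)\zeta\Psi\ra=\||\nabla\zeta|\Psi\|^2\le k\|\zeta\Psi\|^2 .
\]
Since $E$ is low, the energy of the first $k$ particles in the state $\zeta\Psi$ (without the term $\beta O_s$) is at most $(C_0+2)k\|\zeta\Psi\|^2$.

Apply Lemma \ref{lem:super} to these $k$ particles, with $A=8(C_0+2)$ and $I=\{d\le D\}$. The constant $D$ is chosen below. For $k$ large, the expected number of these particles in $I$ is at most $k/4$. So, with probability at least $1/2$ in the state $\zeta\Psi/\|\zeta\Psi\|$, at least $k/2$ of them lie outside $I$. On that event, $\zeta\le e^{-Dk/2}$. Writing $(n)_k=n(n-1)\cdots(n-k+1)$, we obtain
\[
\la\Psi,(n_0)_k\Psi\ra\le\int\zeta^2\tilde\sigma_k^2\le2e^{-Dk/2}\int\zeta\,\tilde\sigma_k^2\le2e^{-Dk/2}C_1^kM .
\]
The last step is Minkowski's inequality for $\sum_ie^{-d(z_i)}$, and $C_1$ is a universal constant.

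Choose $D$ so that $C_1e^{-D/2}\le1/8$. Since $n^k\le2^k(n)_k+(2k)^k$, we get $M\le2\cdot4^{-k}M+(2k)^k$. Hence $M\le2(2k)^k$. So all moments of all $n_j$ are bounded. Note that the required smallness of $r$ does not depend on $k$.

Finally, we apply (i) with $t=1$, and Cauchy--Schwarz. By Mehler's formula, the transverse kernel of $e^{-h}$ has squared $L^2(\gamma_1)$-norm at most $2e^{|y|^2/2r^2}$. Therefore
\[
\sigma_k^2\lesssim\Big(\prod_{i\le k}e^{|y_i|^2/2r^2}\Big)\,e^{\Delta}\big(\tilde\sigma_k^2\big).
\]
The last factor is bounded, by the moment estimate. This proves (ii).

\medskip
{\it Proof of (iii).} We use the notation $\Omega_L$ for either family. Lemma \ref{lem:super} with $A=\mu+2$ shows that the minimum is attained, and that $-CL\le\Omega_L\le0$.

Fix a small $d>0$, and assume $s,a_0\le d$. Let $\Omega_L^D\ge\Omega_L$ be the infimum restricted to states with no particle within distance $d$ of the point $0$. Such states on $\T_L$ and $\T_{L'}$ can be joined without interaction, and $O_s$ is additive under this operation. So $\Omega_{L+L'}\le\Omega^D_L+\Omega_{L'}^D$.

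Conversely, let $\Psi$ be a minimizer on $\T_{L+L'}$, and mark two points at distance $L$. Multiply $\Psi$ by $\prod_i\eta(z_i)$, where $\eta$ vanishes within distance $d$ of the marked points and equals $1$ beyond distance $2d$. Since $\tilde\sigma_1\lesssim1$, the squared norm is at least $1-Cd\ge1/2$. The localization error is at most $C/d$. Thus $\Omega_L^D+\Omega^D_{L'}\le\Omega_{L+L'}+C$. The same argument with one marked point gives $\Omega_L^D\le\Omega_L+C$.

Altogether, $|\Omega_{L+L'}-\Omega_L-\Omega_{L'}|\le C$ for all $L,L'\ge1$. The claim follows from the subadditive lemma, applied to $C\pm\Omega_L$. \qed

\section{Lieb--Liniger wave functions: proof of Lemma \ref{lem:reg}}\label{app:LL}

{\it Proof of (i).} Let $k\in\{2,3\}$. We regard $\ph_k$ as a function of $z=(z_1,\dots,z_k)$ with values in $L^2_s(\T_L^{N-k})$. For a large constant $M$, put $B=H_{N-k}^\beta-E+C_0k+M\ge M$. Then
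\begin{equation}\label{eqk}
(-\Delta_z+B)\ph_k=S_0-S_{\rm in}-S_{\rm ex},
\end{equation}
where $\sup_z\|S_0(z)\|\lesssim1$ and
\[
S_{\rm in}=g\sum_{i<j\le k}\delta(z_{ij})\ph_k,\qquad S_{\rm ex}=g\sum_{i\le k<j}\delta(z_{ij})\ph_k .
\]
The traces of $\ph$ on the hyperplanes inherit the bounds on $\sigma_l[\ph]$. For a function $\eta$ on $\T_L$, we expand the square and separate equal from distinct indices $j$. The bounds on $\sigma_{k+1}$ and $\sigma_{k+2}$ then give
\[
\Big\|\sum_{j>k}\eta(z_j)\,\ph_k(z_j,z_2,\dots,z_k)\Big\|\lesssim\|\eta\|_2+\|\eta\|_1 .
\]
We apply this to the heat kernel and its derivatives. For $0\le\alpha\le2$, we find
\begin{equation}\label{heat}
\begin{split}
\|e^{t\Delta}S_{\rm ex}\|_{C^\alpha}&\lesssim(1+t^{-\alpha/2})(1+t^{-1/4}),\\
\|e^{t\Delta}S_{\rm in}\|_{C^\alpha}&\lesssim(1+t^{-\alpha/2})(1+t^{-1/2}).
\end{split}
\end{equation}
The second estimate uses only the bound on $\sigma_k$. Now $(-\Delta+B)^{-1}=\int_0^\infty e^{-tB}e^{t\Delta}dt$. Taking $k=3$ and $\alpha=1/2$ gives the claim about $\ph_3$.

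For $k=2$, let $\tilde\ph=e^{-\vartheta(z_{12})}\ph_2$. Since $2\vartheta''-g\delta$ is bounded, the term $S_{\rm in}$ disappears:
\[
(-\Delta+B)\tilde\ph=2\vartheta'(z_{12})(\partial_1-\partial_2)\tilde\ph+\tilde S_0-e^{-\vartheta(z_{12})}S_{\rm ex}.
\]
Here $\tilde S_0$ is bounded, and the last term satisfies the first estimate in \eqref{heat}. The operator $\nabla(-\Delta+B)^{-1}$ has norm $\lesssim M^{-1/2}$ on both the vector-valued $L^2$ and $L^\infty$ spaces. For large $M$, the Neumann series for $\nabla\tilde\ph$ therefore converges in both, and $\nabla\tilde\ph$ is bounded.

Using the equation once more, with $\alpha=4/3$, we find that $\tilde\ph$ is bounded in $C^{4/3}$. By symmetry, $(\partial_1-\partial_2)\tilde\ph$ vanishes for $z_1=z_2$. Since $D_{12}\ph_2=e^{\vartheta}(\partial_1-\partial_2)\tilde\ph$, this proves \eqref{Dbound}.

\medskip
{\it Proof of (ii).} We may take $\ph$ positive. It is translation invariant and tame. Placing single particles in disjoint intervals of a large fixed length shows that $\Omega^{\rm LL}_L\le-cL$. Hence $N\ge cL/\mu$. So there is an interval $I$ of bounded length with $\int_{I^3}\sigma_3^2\ge1$, and a point $z^*\in I^3$ with $\sigma_3(z^*)\ge c$. We show that $\sigma_3\ge c'>0$ on all of $I^3$.

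Let $E$ be the eigenvalue of $\ph$, and put $A=-\Delta_z+\HL_{N-3}-E$. Let $\Gamma$ be the sum of the interactions that involve one of the first three particles, so that $(A+\Gamma)\ph_3=0$. Set
\[
\xi=e^{-A}\ph_3,\qquad\eta=\int_0^1e^{-tA}\,\Gamma\,e^{-(1-t)A}\ph_3\,dt .
\]
The Feynman--Kac formula and Jensen's inequality give the pointwise bounds
\[
\xi\,e^{-\eta/\xi}\le\ph_3\le\xi .
\]
By the argument for Proposition \ref{prop:apriori}(i), the densities of $e^{-(1-t)A}\ph_3$ in up to two additional variables are bounded. So \eqref{heat} with $\alpha=0$ applies, and $\sup_z\|\eta(z)\|\lesssim1$. A second use of Jensen's inequality, for the probability density $\xi(z)^2/\|\xi(z)\|^2$, yields
\[
\sigma_3(z)\ge\|\xi(z)\|\,e^{-C/\|\xi(z)\|}.
\]

It remains to bound $\|\xi(z)\|$ from below. The function $\xi$ is the convolution of a Gaussian with a non-negative function whose norm is bounded uniformly in $z$. We split off the tail of the Gaussian. For each $\eps>0$ and $z\in I^3$, this gives $\xi(z^*)\le C_\eps\xi(z)+\xi_\eps$ with $\|\xi_\eps\|\le\eps$. Since $\|\xi(z^*)\|\ge\sigma_3(z^*)\ge c$, we obtain $\|\xi(z)\|\gtrsim1$. Thus $\sigma_3\ge c'$ on $I^3$. By translation invariance,
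\[
T(\ph,\ph)=\frac16\int_{\T_L}\sigma_3(x,x,x)^2dx\gtrsim L .
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Bo} L. Bo{\ss}mann. Derivation of the 1d NLS equation from the 3d quantum many-body dynamics of strongly confined bosons. arXiv:1803.11011.

\bibitem{CSZ} V. V. Cheianov, H. Smith, M. B. Zvonarev. Three-body local correlation function in the Lieb--Liniger model: bosonization approach. {\it J. Stat. Mech.} (2006), P08015.

\bibitem{Dy} F. J. Dyson. Ground-state energy of a hard-sphere gas. {\it Phys. Rev.} {\bf 106} (1957), 20--26.

\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof. ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules. {\it Phys. Rev. A} {\bf 16} (1977), 1782--1785.

\bibitem{LL} E. H. Lieb, W. Liniger. Exact analysis of an interacting Bose gas. I. The general solution and the ground state. {\it Phys. Rev.} {\bf 130} (1963), 1605--1616.

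\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason. One-dimensional behavior of dilute, trapped Bose gases. {\it Commun. Math. Phys.} {\bf 244} (2004), 347--393.

\bibitem{LY} E. H. Lieb, J. Yngvason. Ground state energy of the low density Bose gas. {\it Phys. Rev. Lett.} {\bf 80} (1998), 2504--2507.

\bibitem{MSS} I. E. Mazets, T. Schumm, J. Schmiedmayer. Breakdown of integrability in a quasi-one-dimensional ultracold bosonic gas. {\it Phys. Rev. Lett.} {\bf 100} (2008), 210403.

\bibitem{MSESL} A. Muryshev, G. V. Shlyapnikov, W. Ertmer, K. Sengstock, M. Lewenstein. Dynamics of dark solitons in elongated Bose--Einstein condensates. {\it Phys. Rev. Lett.} {\bf 89} (2002), 110401.

\bibitem{Ol} M. Olshanii. Atomic scattering in the presence of an external confinement and a gas of impenetrable bosons. {\it Phys. Rev. Lett.} {\bf 81} (1998), 938--941.

\bibitem{Pr} L. Pricoupenko. The three-body pseudo-potential for atoms confined in one dimension. arXiv:1806.07600.

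\bibitem{SY} R. Seiringer, J. Yin. The Lieb--Liniger model as a limit of dilute bosons in three dimensions. {\it Commun. Math. Phys.} {\bf 284} (2008), 459--479.

\bibitem{TPG} S. Tan, M. Pustilnik, L. I. Glazman. Relaxation of a high-energy quasiparticle in a one-dimensional Bose gas. {\it Phys. Rev. Lett.} {\bf 105} (2010), 090404.

\bibitem{TN} T. Tanaka, Y. Nishida. Resonant two-cluster scattering in a quasi-one-dimensional Bose gas. arXiv:2603.28250.

\end{thebibliography}
\end{document}
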